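\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\gp}[1]{\langle #1\rangle}

\title{Bicombings and conjugator length in hyperbolic-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping torus of any automorphism of a torsion-free hyperbolic group has an equivariant synchronous bicombing by paths of linear length, and that its conjugator length function is at most linear. For free groups, the second statement answers a question of Bridson, Riley and Sale. It follows that all these mapping tori satisfy a quadratic isoperimetric inequality, which extends the theorem of Bridson and Groves, and that they have solvable conjugacy problem. The main step is the construction of Lipschitz barycenters in mapping tori of polynomially growing automorphisms.
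\end{abstract}

\maketitle

\section{Introduction}

\subsection{Suspensions and curvature}

An automorphism $\alpha$ of a finitely presented group $G$ has a suspension $G\rtimes_\alpha\Z$, and one may ask how much of the geometry of $G$ survives there. Two functions provide a test. The Dehn function counts the relations needed to contract a loop of length $n$. The conjugator length function bounds the length of a shortest conjugator between two conjugate elements of total length at most $n$.

For $G=\Z^2$, little survives. The Dehn function of the suspension is quadratic when $\alpha$ has finite order, cubic when $\alpha$ is a non-trivial unipotent matrix, and exponential when $\alpha$ is Anosov. Thus even polynomial growth of $\alpha$ can destroy non-positive curvature.

Hyperbolic fibers seem to behave better. Suspensions of hyperbolic surface groups are automatic \cite{Ep}, so their Dehn functions are at most quadratic. For free groups, the quadratic bound is a theorem of Bridson and Groves \cite{BG}, preceded by work of Macura \cite{Mac} on polynomially growing automorphisms, and the conjugacy problem was solved in \cite{BMMV} (see also \cite{BG}). The usual forms of non-positive curvature do not account for these results. Gersten found a free-by-cyclic group with no geometric action on a CAT(0) space \cite{Ger}, and many free-by-cyclic groups are not even coarse median \cite{MP}.

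\subsection{Inside the parabolic subgroups}

Say that $\alpha$ is \emph{polynomially growing} if, for every $g\in G$, the length of the conjugacy class of $\alpha^n(g)$ is bounded by a polynomial in $n$. After work on free groups and free products \cite{GaL,Gho,DL}, Dahmani and Krishna \cite{DK} proved that every suspension of a torsion-free hyperbolic group is hyperbolic relative to suspensions of polynomially growing automorphisms. This locates the difficulty in the parabolic subgroups, but does not describe their geometry. When $\alpha$ is polynomially growing, the whole group is parabolic.

Basic questions have therefore remained open. Bridson, Riley and Sale ask whether all free-by-cyclic groups have linear conjugator length \cite[Open problem 4.16]{BRS2}. They proved this for one family of polynomially growing examples \cite{BRS1}, and Gillis gave further evidence \cite{Gil}. Beyond free groups, Martino recently treated the conjugacy problem in suspensions of one-ended hyperbolic groups \cite{Mar}. Our purpose is to give a form of non-positive curvature, and a linear bound on conjugators, that hold for all automorphisms of all torsion-free hyperbolic groups.

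\subsection{Polynomial growth and barycenters}

For a metric space $X$, let $\Prob(X)$ be the set of finitely supported probability measures on $X$. The Wasserstein distance $W(\mu,\nu)$ is the minimum of $\int d(x,y)$ over the couplings of $\mu$ and $\nu$. Let $\Gamma$ be a group with a word metric. A \emph{barycenter} on $\Gamma$ is a $\Gamma$-equivariant map $\beta:\Prob(\Gamma)\to\Gamma$ such that, for some $C$ and all $\mu,\nu$,
\[ d(\beta\mu,\beta\nu)\le C\,W(\mu,\nu)+C. \]
This is a coarse version of a classical feature of non-positively curved spaces \cite{Stu,Nav}.

\begin{theorem}\label{thm:poly}
Let $\alpha$ be a polynomially growing automorphism of a torsion-free hyperbolic group $G$. Then $G\rtimes_\alpha\Z$ has a barycenter, and its conjugator length function is at most linear.
\end{theorem}

As in \cite{DK}, we argue by induction on the Kurosh rank, cutting the suspension along lines and planes. What is new is a combination theorem for these splittings (Theorem \ref{thm:comb}). The danger is that a constant may be lost at each of the arbitrarily many lines that separate two points. To avoid it, we think of the projection $\tau$ to $\Z$ as time, and tilt the metric in two opposite ways:
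\[ d^\pm(x,y)=d(x,y)\pm\varepsilon\big(\tau(y)-\tau(x)\big). \]
The sum of the two tilted distances from $x$ to a line measures how far the line is. Their difference selects a point on the line. Both are Lipschitz in $x$, with a constant that does not depend on the line. The key estimate (Lemma \ref{lem:coord}) says that, from one line to the next, the displacement of the selected point is controlled by the increase of the sum. This inequality can be integrated against a measure, and its terms telescope.

\subsection{Main result}

A \emph{Lipschitz bicombing} of $\Gamma$ is a $\Gamma$-equivariant map $\sigma:\Gamma\times\Gamma\times[0,1]\to\Gamma$ such that $\sigma(x,y,0)=x$, $\sigma(x,y,1)=y$ and, for some $C$,
\[ d\big(\sigma(x,y,u),\sigma(x',y',u')\big)\le C\big(d(x,x')+d(y,y')+|u-u'|\,d(x,y)+1\big). \]
If the path from $x$ to $y$ is run in time $d(x,y)$, one gets a synchronous two-sided combing in the usual sense, by paths of linear length.

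\begin{theorem}\label{thm:main}
Let $\alpha$ be any automorphism of a torsion-free hyperbolic group $G$, and let $\Gamma=G\rtimes_\alpha\Z$.
\begin{enumerate}
\item The group $\Gamma$ has a Lipschitz bicombing.
\item There is $C$ such that any two conjugate elements $g,h\in\Gamma$ are conjugated by an element of length at most $C(|g|+|h|)$.
\end{enumerate}
\end{theorem}

For $G$ free, the second assertion solves the problem of Bridson, Riley and Sale. The first applies in particular to Gersten's group. We do not prove that the combing paths are quasigeodesics, which is the additional requirement in the definition of semihyperbolicity \cite{AB}. It is not needed for the following consequences.

\begin{cor}\label{cor:dehn}
The Dehn function of $\Gamma$ is linear if $\Gamma$ is hyperbolic, and quadratic otherwise. All asymptotic cones of $\Gamma$ are contractible.
\end{cor}

\begin{cor}\label{cor:conj}
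The conjugacy problem in $\Gamma$ and the $\alpha$-twisted conjugacy problem in $G$ are solvable. Moreover, there is $C$ such that, for all $g,h\in G$, if $\alpha^n(g)$ is conjugate to $h$ in $G$ for some $n\in\Z$, then this holds for some $n$ with $|n|\le C(|g|+|h|)$.
\end{cor}

The constants and the algorithms depend on $G$ and $\alpha$.

\section{Lines and barycenters}

We write $a\preceq b$ for $a\le Cb+C$, where $C$ depends only on data that have been fixed. The word ``bounded'' and the notation $O(1)$ have the same scope.

\subsection{Timed groups}

A \emph{timed group} is a finitely generated torsion-free group $\Gamma$ with a non-zero homomorphism $\tau:\Gamma\to\Z$, called the time. A \emph{model} of $\Gamma$ is a connected graph $X$ on which $\Gamma$ acts freely with finite quotient, together with invariant positive integer edge lengths and an integer function $\tau$ on the vertices such that $\tau(\gamma x)=\tau(\gamma)+\tau(x)$. By a point of $X$ we mean a vertex. The function $\tau$ is Lipschitz. Any two models are related by an equivariant quasi-isometry, which changes time by a bounded amount.

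A \emph{line} is an orbit $\ell=\gp{g}x$ with $\tau(g)>0$. We call $g$ its \emph{director} and $d(x,gx)$ its \emph{size}. For $t\in\R$, let $\ell(t)$ be the last point of $\ell$ of time at most $t$. Up to the action of $\Gamma$, there are finitely many lines of size at most $R$. They satisfy
\begin{equation}\label{eq:line}
d(\ell(s),\ell(t))\preceq|s-t|,\qquad d\big(y,\ell(\tau(y))\big)\preceq d(y,\ell).
\end{equation}
The \emph{gap} between two lines is the function $f(t)=d(\ell(t),\ell'(t))$. Two lines are \emph{$N$-parallel} if their directors have a common power of time $N>0$. This relation is transitive, and it makes the gap $N$-periodic.

\subsection{Tame groups}

Barycenters on a model are defined as on $\Gamma$. Since $\Gamma$ is torsion-free, it acts freely on $\Prob(X)$, so choices depending on a measure can be made equivariantly. For $\mu\in\Prob(X)$, we write $\varphi(\mu)$ for the integral of a function $\varphi$, and $r\mu$ for the image of $\mu$ under a map $r$. If $\varphi$ and $r$ are $K$-Lipschitz, so are $\mu\mapsto\varphi(\mu)$ and $\mu\mapsto r\mu$.

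Let $A<\Gamma$ be free abelian of finite rank, and let $x\in X$. A barycenter $\beta$ is \emph{straight on $A$} if $\beta(\sum_a\mu_a\delta_{ax})$ stays at bounded distance from $a_\mu x$, where $a_\mu\in A$ is a nearest lattice point to the mean $\sum_a\mu_a a\in A\otimes\R$. This does not depend on $x$, and it passes to subgroups of $A$.

\begin{defn}
A timed group is \emph{tame} if it has the following properties.
\begin{enumerate}
\item[(T1)] It has a barycenter that is straight on $\gp g$ for each $g$ with $\tau(g)>0$. The bound may depend on $g$.
\item[(T2)] For each $R$ there are $N$ and $C$ such that any two lines of size at most $R$ either are $N$-parallel, or have a gap satisfying
\[|s-t|\le C\big(f(s)+f(t)+1\big)\quad\text{for all }s,t.\]
\item[(T3)] There is $C$ such that, for all $g\in\Gamma$ and $x,y\in X$, some element $\gamma$ of the centralizer $Z(g)$ satisfies
\[d(\gamma x,y)\le C\big(d(x,gx)+d(y,gy)+1\big).\]
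\end{enumerate}
\end{defn}

These properties do not depend on the model, and are unchanged when $\tau$ is multiplied by a positive integer. In a Cayley graph, the elements conjugating $x^{-1}gx$ to $y^{-1}gy$ are the $(\gamma x)^{-1}y$ with $\gamma\in Z(g)$. Hence (T3) says exactly that conjugator length is at most linear.

To prove (T2), we will assume that
\begin{equation}\label{eq:close}
L:=f(s)+f(t)+1\le\delta|s-t|
\end{equation}
for some $s,t$, with $\delta$ small in terms of $R$, and show that the directors have a common power of bounded positive time. In doing so we may move a line by a bounded distance, or replace its director by a bounded power.

\subsection{Groups with a central direction}

We recall a standard fact.

\begin{lemma}\label{lem:proj}
Let a hyperbolic group act properly and cocompactly on a connected graph. For each $R$ there is $C$ with the following property. If $d(x,gx)\le R$ and $d(x',g'x')\le R$, then either the nearest point projection of $\gp gx$ to $\gp{g'}x'$ has diameter at most $C$, or the two orbits are infinite, at Hausdorff distance at most $C$, and $g^m=g'^{m'}$ for some $0<|m|,|m'|\le C$.
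\end{lemma}

\begin{proof}
There are finitely many such orbits up to translation, and each is finite or a quasigeodesic. A large projection forces them to stay uniformly close for a long time. By properness, two of the corresponding elements $g^{-i}g'^{j}$ coincide, with $i$ in an interval of bounded length. The orbits then have the same endpoints.
\end{proof}

\begin{lemma}\label{lem:central}
Let $\Gamma$ be a timed group with a central element $z$ such that $\tau(z)>0$ and $H=\Gamma/\gp z$ is hyperbolic. Then $\Gamma$ is tame, and it has a barycenter that is straight on $\gp{g,z}$ for every $g\in\Gamma$.
\end{lemma}

\begin{proof}
A bar denotes the image in $H$. The map $\gamma\mapsto(\bar\gamma,\tau(\gamma))$ embeds $\Gamma$ with finite index in $H\times\Z$, and we use it to estimate distances.

We use the injective hull of $H$. Consider the set of functions $F:H\to\R$ such that $F(y)+F(y')\ge d(y,y')$ for all $y,y'$. By \cite[Propositions 1.3, 3.1 and 3.7]{Lang}, this set has an $H$-equivariant self-map $p$, which is $1$-Lipschitz for the supremum distance, such that $p(F)\le F$ and $\inf p(F)<C_0$, for a constant $C_0$. For $\mu\in\Prob(\Gamma)$, the function $F_\mu(y)=\int d(y,\bar\gamma)\,d\mu(\gamma)$ lies in this set. Choose $\beta\mu\in\Gamma$, equivariantly, so that
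\[ p(F_\mu)(\overline{\beta\mu})\le C_0,\qquad |\tau(\beta\mu)-\tau(\mu)|\le\tau(z). \]
For all $y\in H$ we have
\[ d(\overline{\beta\mu},y)\le C_0+p(F_\mu)(y)\le C_0+F_\mu(y). \]
The first inequality, with $y=\overline{\beta\nu}$, gives $d(\overline{\beta\mu},\overline{\beta\nu})\le 2C_0+W(\bar\mu,\bar\nu)$. So $\beta$ is a barycenter.

Let $\mu$ be supported on $\gp{g,z}$. The time of $\beta\mu$ is as straightness requires, and so is its image in $H$ if $\bar g$ has finite order. Otherwise, $d(\bar g^i,\bar g^j)=\lambda|i-j|+O(1)$ with $\lambda>0$. Let $n$ be the mean exponent of $\bar g$ under $\bar\mu$. For large $k$,
\[d(\overline{\beta\mu},\bar g^{\pm k})\le\lambda(k\mp n)+O(1).\]
These two bounds add up to $d(\bar g^{-k},\bar g^k)+O(1)$. By hyperbolicity, $\overline{\beta\mu}$ is at bounded distance from $\bar g^{\lfloor n\rfloor}$. This proves straightness, and (T1).

For (T2), assume \eqref{eq:close} for lines with directors $g,g'$. The distance in $H$ between $\bar\ell(s)$ and $\bar\ell(t)$ is $|s-t|\,\|\bar g\|/\tau(g)+O(1)$, where $\|\cdot\|$ is the stable length. The speed $\|\bar g\|/\tau(g)$ takes finitely many values on lines of size at most $R$. For small $\delta$, the two speeds are therefore equal. If they vanish, bounded powers of $g$ and $g'$ lie in $\gp z$, and we are done. If not, $\bar\ell$ has a large projection to $\bar\ell'$, and Lemma \ref{lem:proj} gives $\bar g^m=\bar g'^{m'}$ with bounded exponents and $m>0$. By \eqref{eq:close} the two orbits run in the same direction, so $m'>0$. Equality of speeds gives $m\tau(g)=m'\tau(g')$. Hence $g^m=g'^{m'}$.

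Finally, $Z(g)$ is the full preimage of $Z(\bar g)$. So (T3) follows from the linear bound on conjugator length in hyperbolic groups \cite[III.$\Gamma$.2]{BH}.
\end{proof}

\subsection{Relative hyperbolicity}

The next proposition reduces Theorem \ref{thm:main} to the parabolic subgroups.

\begin{prop}\label{prop:rh}
Let $\Gamma$ be finitely generated and hyperbolic relative to finitely many subgroups $P_i$.
\begin{enumerate}
\item If each $P_i$ has a Lipschitz bicombing, so does $\Gamma$.
\item If each $P_i$ has at most linear conjugator length, so does $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (2) is due to Antol\'in and Sale \cite{AS}. They bound the permutation conjugacy length function of $\Gamma$ by those of the $P_i$, and this function differs from conjugator length by at most a linear term.

For (1), let $d$ be a word metric for a finite generating set. The $P_i$ are undistorted \cite{Osin}. A relative geodesic is a geodesic in the Cayley graph obtained by adding all elements of the $P_i$ as generators. There is $K\geq1$ with the following two properties, where distances are measured with $d$.
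\begin{itemize}
\item Each vertex of a relative geodesic is within $K$ of any $d$-geodesic with the same endpoints \cite[Lemma 8.8]{Hru}.
\item Take two relative geodesics whose respective endpoints are at distance at most $1$. Each vertex of one is within $K$ of a vertex of the other. If one has an edge of $d$-length more than $K$ in a coset of some $P_i$, the other has an edge in the same coset, and the respective endpoints of these edges are within $K$ \cite[Theorem 3.23]{Osin}.
\end{itemize}
For $x\ne y$, choose equivariantly a relative geodesic $x=p_0,\dots,p_k=y$, and put $t_j=d(x,p_j)$. The first property, applied to initial subpaths, gives
\begin{equation}\label{eq:clock}
d(p_i,p_j)-2K\le t_j-t_i\le d(p_i,p_j)\qquad(i\le j).
\end{equation}
Given $0\le t\le d(x,y)$, take the least $j$ with $t_j\le t\le t_{j+1}$. If $t_j<t_{j+1}$ and the edge $p_jp_{j+1}$ is labelled in some $P_i$, let $c(t)$ be the point of parameter $(t-t_j)/(t_{j+1}-t_j)$ on the combing path from $p_j$ to $p_{j+1}$ in their coset. Otherwise let $c(t)=p_j$. Set $\sigma(x,y,u)=c(u\,d(x,y))$ for $0<u<1$, and $\sigma(x,x,u)=x$.

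By \eqref{eq:clock}, we have $d(c(t),p_i)\preceq|t-t_i|$, first for $i=j,j+1$ and then for all $i$. Two parameters $t,t'$ either use the same $j$, or have some $t_i$ within $2K$ of the interval between them. In both cases $d(c(t),c(t'))\preceq|t-t'|$.

It remains to compare $c(t)$ with $c'(t')$, where $c'$ is built from endpoints within distance $1$ of $x,y$, and $|t-t'|\le2$. Suppose that $t$ is within $10K$ of some $t_i$. Then $p_i$ is within $K$ of a vertex $p'_{i'}$, and $|t_i-t'_{i'}|\le K+1$. Both $c(t)$ and $c'(t')$ are then at bounded distance from $p_i$. Otherwise, the edge $p_jp_{j+1}$ is long, and is matched by an edge $p'_{j'}p'_{j'+1}$ in the same coset. The number $t'$ lies in $[t'_{j'},t'_{j'+1}]$, more than $2K$ from its ends, so by \eqref{eq:clock} this edge is the one that defines $c'(t')$. The two parameters in $[0,1]$ differ by $O(1/d(p_j,p_{j+1}))$. The bicombing inequality in the coset bounds $d(c(t),c'(t'))$.
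\end{proof}

\section{Combination along lines and planes}

\subsection{Transverse trees}

Let $\Gamma$ be a timed group. Consider a $\Gamma$-tree $T$, not a point, with finite quotient and finitely generated vertex stabilizers. Assume that it is bipartite, with an invariant coloring in black and white, and that black vertices have finite valence. The letter $b$ will denote a black vertex, $v$ a white one, and $c$ either kind. We say that $T$ is \emph{transverse} in the two following cases.
\begin{enumerate}
\item[(I)] Each $\Gamma_b$ is infinite cyclic, and $\tau$ is non-zero on it.
\item[(II)] Each $\Gamma_c$ has a central element $z_c$ of positive time, with $\Gamma_c/\gp{z_c}$ hyperbolic. Each $\Gamma_b$ is virtually $\Z^2$. Each $z_v$ fixes all edges at $v$, and $\gp{z_v}$ has finite index in the intersection of the stabilizers of any two distinct such edges.
\end{enumerate}

\begin{theorem}\label{thm:comb}
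If a timed group has a transverse tree whose vertex stabilizers are tame for the restriction of $\tau$, then it is tame.
\end{theorem}

The proof occupies this section. We use a model that is a tree of spaces. Its vertex set is $X=\bigsqcup_cX_c$, where $\gamma X_c=X_{\gamma c}$ and $\Gamma_c$ acts freely and transitively on $X_c$. Finitely many orbits of edges make each $X_c$ connected, and join $X_c$ to $X_{c'}$ exactly when $c$ and $c'$ are adjacent. Let $\pi:X\to T$ be the projection.

Since edge groups have finite index in black groups, $X_b$ lies in a bounded neighborhood of $X_v$ whenever $b$ and $v$ are adjacent. The subgraph $Y_v$ spanned by $X_v$ and the adjacent $X_b$ is a model of $\Gamma_v$.

Once $X$ is chosen, we fix a rational $\varepsilon>0$ such that $\varepsilon\tau$ is $\frac12$-Lipschitz, and define $d^\pm$ as in the introduction. These functions are $\Gamma$-invariant, satisfy the triangle inequality, and take values in a discrete set. Moreover
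\[ \tfrac12d\le d^\pm\le\tfrac32d,\qquad d^+(x,y)=d^-(y,x). \]
They are additive along geodesics of $X$.

\subsection{Gates}

A path that approaches $X_b$ efficiently does so near a particular line, which we call a gate. In case (II), gates come from the strips that join boundary planes, as in graph manifolds \cite{CK}.

\begin{lemma}\label{lem:gates}
One can choose $X$ so that the $X_c$ and $Y_v$ are undistorted, and so that there is an equivariant family of non-empty sets $Q_b(x)\subset X_b$, for $x\notin X_b$, with the following properties.
\begin{enumerate}
\item[(G1)] The pairs $(b,Q_b(x))$ form finitely many orbits. The stabilizer of such a pair is generated by an element of positive time, and has finitely many orbits in $Q_b(x)$.
\item[(G2)] If $d_T(b,\pi x)\ge2$, then $Q_b(x)$ depends only on the first two edges of $[b,\pi x]$. If $x,x'\notin X_b$ are adjacent, then $Q_b(x)$ and $Q_b(x')$ are at bounded Hausdorff distance.
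\item[(G3)] For $y\in X_b$ and each sign, $d(y,Q_b(x))\preceq d^\pm(x,y)-d^\pm(x,X_b)$.
\item[(G4)] Let $b$ be adjacent to $v$, and let $\ell\subset X_v$ be a line of size at most $R$. There is a line $\ell^*\subset X_b$ of bounded size such that $d(x,\ell^*)\preceq d(x,X_b)$ for all $x\in\ell$. Here the constants depend on $R$.
\end{enumerate}
\end{lemma}

Taking in (G3) a point $y$ that realizes $d^+(x,X_b)$, one gets
\begin{equation}\label{eq:gate}
d(x,Q_b(x))\preceq d(x,X_b).
\end{equation}

\begin{proof}
In case (I), take any such model, and $Q_b(x)=X_b$. This is a line, so it is undistorted, and (G1)--(G4) are immediate. If $x\notin Y_v$ is separated from $X_v$ by $X_b\subset Y_v$, send $x$ to $X_b(\tau(x))$. This defines a Lipschitz retraction onto $Y_v$ with its own path metric. Hence $Y_v$ and $X_v$ are undistorted.

Consider case (II). Choose the $z_v$ equivariantly. Replace them by powers so that they all have the same time $M$, and so that time varies by at most $M$ along each edge of each $X_b$. For all adjacent $b,v$ and all $y\in X_b$, add an edge from $y$ to $z_vy$. Call the edges inside the $X_b$ \emph{short}, and the others \emph{long}. For the moment, all have length $1$.

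The graph $\bar Y_v=\gp{z_v}\backslash Y_v$ is hyperbolic, and the images $\bar X_b$ of its black spaces are quasiconvex. Each is at bounded Hausdorff distance from an orbit of an infinite cyclic subgroup of the image of the edge group. By Lemma \ref{lem:proj} and the last condition of (II), distinct $\bar X_b$ have uniformly bounded projections to one another.

Given $x\notin X_b$, let $v$ be the neighbor of $b$ toward $\pi x$. Put $S=\{x\}$ if $\pi x=v$. Otherwise put $S=X_{b'}$, where $b'$ follows $v$ on $[b,\pi x]$. Define $Q_b(x)$ as the preimage in $X_b$ of the set of all nearest point projections of $\bar S$ to $\bar X_b$. This last set has bounded diameter. So there are finitely many orbits of gates, and the stabilizer of $(b,Q_b(x))$ contains $\gp{z_v}$ with finite index. Being torsion-free, it is cyclic. This gives (G1). Property (G2) holds because projections are coarsely Lipschitz.

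We now choose the lengths. Consider a path with endpoints $y,y'\in X_b$ and non-empty interior outside $X_b$. It lies on the side of one neighbor $v$ of $b$. Say that it has $k\ge2$ long edges and $k'$ short ones. The gate in $X_b$ of the current point starts near $y$ and ends near $y'$. It moves a bounded amount across a long edge, and does not move across a short edge. Hence, for some $n$, the point $z_v^ny$ is joined to $y'$ by at most $C_1k$ edges of $X_b$. Comparing times gives $|n|M\le Mk'+C_2k$. Thus $y$ and $y'$ are joined in $X_b$ by at most $k'+C_3k$ edges. Give the long edges an integer length greater than $C_3$, keeping the same gates. The path is then not a geodesic. So each $X_b$ is convex, and consequently each $Y_v$ is convex. This proves undistortion.

For (G3), keep the notation $v,S$, and take a geodesic that realizes $d^\pm(x,\gp{z_v}y)$. Its first point in $Y_v$ lies in $S$, and it stays in $Y_v$ from then on. A subpath from $u$ to $u'$ realizes $d^\pm(u,\gp{z_v}u')$, since otherwise we could shorten it and translate the remainder by a power of $z_v$. Its length is therefore at most $3d(u,\gp{z_v}u')$. So the part in $Y_v$ projects to a uniform quasigeodesic of $\bar Y_v$ from $\bar S$ to $\bar X_b$. Such a path passes near the projection of its origin to $\bar X_b$. Hence our geodesic passes at bounded distance from some $q\in Q_b(x)$, and
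\[ d^\pm(x,y)\ge d^\pm(x,q)+d^\pm(q,\gp{z_v}y)-O(1)\ge d^\pm(x,X_b)+\tfrac12d(y,Q_b(x))-O(1). \]

For (G4), apply Lemma \ref{lem:proj} to $\bar\ell$ and $\bar X_b$. If the projection is bounded, the gates of the points of $\ell$ are at bounded Hausdorff distance from one orbit $\ell^*\subset X_b$ of $\gp{z_v}$, and \eqref{eq:gate} applies. Otherwise $\ell$ is in a bounded neighborhood of $X_b$, and a bounded power of its director lies in $\Gamma_b$. Take for $\ell^*$ a nearby orbit of this power.
\end{proof}

By (G2), we may write $Q_b(c)$ when $d_T(b,c)\ge2$. By (G1), a gate $Q\subset X_b$ is at bounded Hausdorff distance from a line of bounded size, whose director preserves $Q$ and fixes all neighbors of $b$. We treat $Q$ as such a line. In particular, $Q(t)$ denotes a point of $Q$ with time nearest to $t$, and \eqref{eq:line} holds.

Apply (T2) in the models $Y_v$. We obtain an integer $N$ such that the stabilizer of each gate $Q$ has a unique element $z_Q$ of time $N$, and such that two gates $Q,Q'$ in a common $Y_v$, with gap $f$, satisfy
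\begin{equation}\label{eq:dich}
z_Q=z_{Q'},\qquad\text{or}\qquad |s-t|\preceq f(s)+f(t)\ \text{ for all }s,t.
\end{equation}
In the first case, $|f(s)-f(t)|$ is bounded.

\subsection{Retractions and depths}

\begin{lemma}\label{lem:coord}
There are equivariant families of uniformly Lipschitz maps $r_c:X\to X_c$ and $D_c:X\to[0,\infty)$, with $r_c(x)=x$ and $D_c(x)=0$ for $x\in X_c$, and a constant $C$, such that the following holds. If $c,c'$ are adjacent and $c'$ is farther from $\pi x$ than $c$, then
\begin{equation}\label{eq:key}
D_{c'}(x)-D_c(x)\ge1,\qquad d\big(r_c(x),r_{c'}(x)\big)\le C\big(D_{c'}(x)-D_c(x)\big).
\end{equation}
\end{lemma}

\begin{proof}
For black $b$, put $h_b^\pm(x)=d^\pm(x,X_b)$, and
\[ D_b(x)=h_b^+(x)+h_b^-(x)+d_T(\pi x,b),\qquad t_b(x)=\tau(x)+\frac{h_b^+(x)-h_b^-(x)}{2\varepsilon}. \]
For $x\notin X_b$, let $r_b(x)=Q(t_b(x))$, where $Q=Q_b(x)$. For white $v\ne\pi x$, let $b$ be its neighbor toward $\pi x$. Put $D_v(x)=D_b(x)+1$, and let $r_v(x)$ be a point of $X_v$ nearest to $r_b(x)$. All choices can be made equivariantly, since $\Gamma$ acts freely on $X$.

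The functions $h_b^\pm$, $t_b$ and $D_c$ are uniformly Lipschitz. By \eqref{eq:line} and \eqref{eq:gate},
\begin{equation}\label{eq:first}
d(x,r_b(x))\preceq h_b^+(x)+h_b^-(x).
\end{equation}
So $r_b$ sends adjacent points to points at bounded distance: use (G2) if both are outside $X_b$, and \eqref{eq:first} otherwise. The same follows for $r_v$. Thus the $r_c$ are uniformly Lipschitz.

The inequalities \eqref{eq:key} are clear when $c'$ is white. They follow from \eqref{eq:first} when $c'$ is black and $d_T(\pi x,c')\le2$. In the remaining case, $[\pi x,c']$ ends with three vertices $b,v,b'$, and $b\ne\pi x$. We omit $x$ from the notation, and put
\[\Delta^\pm=h_{b'}^\pm-h_b^\pm,\qquad\Delta=\Delta^++\Delta^-.\]
Since $X_b$ separates $x$ from $X_{b'}$, we have $\Delta^\pm\ge0$. Also $D_{b'}-D_v=\Delta+1$ and $|t_{b'}-t_b|\le\Delta/2\varepsilon$. Let $f$ be the gap between $Q=Q_b(x)$ and $Q'=Q_{b'}(x)$. It suffices to prove that $f(t_b)\preceq\Delta$.

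Take a geodesic that realizes $h^+_{b'}$. It crosses $X_b$ at a point $y$, of time $s_+$, and ends at a point $y'$. Then
\[ \Delta^+=\big(d^+(x,y)-h_b^+\big)+d^+(y,y'), \]
and both terms are non-negative. By (G3), $d(y,Q)\preceq\Delta$ and $d(y',Q')$ is bounded. Since $d(y,y')\le2\Delta$, we get $f(s_+)\preceq\Delta$. Moreover
\[ 2\varepsilon\big(s_+-\tau(x)\big)=d^+(x,y)-d^-(x,y)\le h_b^++\Delta-h_b^-, \]
that is, $s_+\le t_b+\Delta/2\varepsilon$. With the other sign, we find a time $s_-\ge t_b-\Delta/2\varepsilon$ such that $f(s_-)\preceq\Delta$.

Now apply \eqref{eq:dich}. In the first case, $f(t_b)\le f(s_+)+O(1)$. In the second, $|s_+-s_-|\preceq\Delta$. The two one-sided bounds then give $|t_b-s_+|\preceq\Delta$, and again $f(t_b)\preceq\Delta$.
\end{proof}

\subsection{Construction of the barycenter}

Choose an equivariant family of barycenters $\beta_c$ on the $X_c$, given by (T1) in case (I) and by Lemma \ref{lem:central} in case (II). If $b$ and $v$ are adjacent, $\beta_b$ and $\beta_v$ are both straight on some free abelian subgroup $A$ of finite index in $\Gamma_b$. A measure on $X_b$ can be moved by a bounded distance to an orbit of $A$, in $X_b$ or in $X_v$, and there both barycenters compute the mean. It follows that, for equal or adjacent $c,c'$,
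\begin{equation}\label{eq:compat}
d(\beta_c\mu,\beta_{c'}\nu)\preceq W(\mu,\nu)\qquad\big(\mu\in\Prob(X_c),\ \nu\in\Prob(X_{c'})\big).
\end{equation}

For $\mu\in\Prob(X)$, each vertex $c$ provides a candidate $p_c(\mu)=\beta_c(r_c\mu)$. We use the depths $D_c$ to choose among them. For adjacent $c,c'$, put $w_{cc'}=|D_c-D_{c'}|$, and
\[ A_{cc'}(x)=\begin{cases}D_c(x)&\text{if }c'\in[c,\pi x],\\-D_c(x)&\text{otherwise.}\end{cases} \]
These functions are uniformly Lipschitz, since a change of sign requires passing through $X_c$, where $D_c$ vanishes. They satisfy
\begin{equation}\label{eq:A}
A_{cc'}+A_{c'c}=w_{cc'}\ge1,\qquad A_{cc'}+A_{cc''}\le0\quad(c'\ne c'').
\end{equation}
Integrating \eqref{eq:key} and using \eqref{eq:compat}, we get
\begin{equation}\label{eq:step}
W(r_c\mu,r_{c'}\mu)\le C\,w_{cc'}(\mu),\qquad d\big(p_c(\mu),p_{c'}(\mu)\big)\le C'\,w_{cc'}(\mu).
\end{equation}
No additive constant is needed here, because $w_{cc'}\ge1$. Finally, put
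\[m_c(\mu)=\max\big(0,\max_{c'}A_{cc'}(\mu)\big).\]
This is uniformly Lipschitz in $\mu$.

\begin{prop}\label{prop:bary}
There is a barycenter $\beta$ on $X$ such that $d(\beta\mu,p_c(\mu))\preceq m_c(\mu)$ for all $c$ and $\mu$.
\end{prop}

\begin{proof}
Given $\mu$, draw an arrow $c\to c'$ when $A_{cc'}(\mu)>0$. By \eqref{eq:A}, each edge carries at least one arrow, and at most one arrow leaves each vertex. An arrow always points toward part of the finite set $\pi(\operatorname{supp}\mu)$. So, following arrows, one arrives either at a vertex with no outgoing arrow, or at an edge with two arrows. Call this vertex or edge the \emph{seat} of $\mu$. By induction on the distance, all other vertices point toward it, so it is unique.

If the seat is a vertex $c$, put $\beta\mu=p_c(\mu)$. If it is an edge $[v,b]$, put
\[ \beta\mu=\beta_v\big((1-\lambda)\,r_v\mu+\lambda\,r_vr_b\mu\big),\qquad\lambda=\lambda(\mu)=\frac{A_{vb}(\mu)}{w_{vb}(\mu)}\in(0,1). \]
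This map is equivariant. Note that $r_vr_b\mu$ is at bounded distance from $r_b\mu$. In the second case, \eqref{eq:compat} and \eqref{eq:step} therefore give
\begin{align*}
d(\beta\mu,p_v(\mu))&\preceq\lambda\,w_{vb}(\mu)=m_v(\mu),\\
d(\beta\mu,p_b(\mu))&\preceq(1-\lambda)\,w_{vb}(\mu)=m_b(\mu).
\end{align*}
Thus the stated estimate holds at the vertices of the seat.

If $c$ is not in the seat and $c\to c'$, then $A_{c'c}(\mu)\le-m_{c'}(\mu)$ by \eqref{eq:A}. Hence
\[ m_c(\mu)=w_{cc'}(\mu)-A_{c'c}(\mu)\ge w_{cc'}(\mu)+m_{c'}(\mu). \]
By \eqref{eq:step}, $d(p_c(\mu),p_{c'}(\mu))\le C'(m_c(\mu)-m_{c'}(\mu))$. Summing along the segment from $c$ to the seat proves the estimate for every $c$.

It remains to show that $d(\beta\mu,\beta\nu)\preceq W$, where $W=W(\mu,\nu)$. For every $c$, we have $d(p_c(\mu),p_c(\nu))\preceq W$. This settles the case where the seats are the same vertex.

If the seats differ, some arrow $c\to c'$ is present for only one of the measures, say for $\mu$. Then $m_c(\mu)\le A_{cc'}(\mu)-A_{cc'}(\nu)\preceq W$, and so $m_c(\nu)\preceq W$ too. We conclude by comparing $\beta\mu$ with $p_c(\mu)$, and $\beta\nu$ with $p_c(\nu)$.

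If both seats are $[v,b]$, the two measures to which $\beta_v$ is applied are at distance $\preceq W+|\lambda(\mu)-\lambda(\nu)|\,w_{vb}(\mu)$, by \eqref{eq:step}. Since
\[ |\lambda(\mu)-\lambda(\nu)|\,w_{vb}(\mu)\le|A_{vb}(\mu)-A_{vb}(\nu)|+|w_{vb}(\mu)-w_{vb}(\nu)|\preceq W, \]
the proof is complete.
\end{proof}

\subsection{Loxodromic elements}

Let $g$ be loxodromic in $T$, and let $b$ be a black vertex of its axis. Put $Q^-=Q_b(g^{-1}b)$ and $Q^+=Q_b(gb)$. A \emph{crossing} is a path in $X$ that meets both $g^{-1}X_b$ and $gX_b$.

\begin{lemma}\label{lem:lox}
Every point $u$ of a crossing of length at most $L$ satisfies $d(u,Q^-)\preceq L$. Moreover, at least one of the following holds.
\begin{enumerate}
\item[(i)] The element $g$ commutes with $z_{Q^-}$.
\item[(ii)] For all $L$, if $u$ and $u'$ each lie on a crossing of length at most $L$, then $d(u,u')\preceq L$.
\end{enumerate}
The constants do not depend on $g$ or $b$.
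\end{lemma}

\begin{proof}
Let $b=b_0,\dots,b_k=gb$ be the black vertices of $[b,gb]$, and let $Q_i=Q_{b_i}(g^{-1}b)$. Then $Q_0=Q^-$, and $Q_k=gQ^-$ by (G2). A crossing meets every $X_{b_i}$. Applying \eqref{eq:gate} to one of its points in $g^{-1}X_b$, and then \eqref{eq:line}, we get
\[d\big(u,Q_i(\tau(u))\big)\preceq L\quad\text{for all }i.\]
If all the $z_{Q_i}$ are equal, then $z_{Q^-}=z_{gQ^-}=gz_{Q^-}g^{-1}$, which is (i). Otherwise, \eqref{eq:dich} for some consecutive pair gives $|\tau(u)-\tau(u')|\preceq L$. Comparing $u$ and $u'$ with points of $Q^-$ gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:comb}}

\subsubsection{Straightness}

We show that the barycenter of Proposition \ref{prop:bary} is straight on $\gp g$, where $\tau(g)>0$. In this part only, constants may depend on $g$.

If $g$ fixes a vertex $c$, use an orbit in $X_c$. A measure $\mu$ on it has $m_c(\mu)=0$ and $p_c(\mu)=\beta_c\mu$, so straightness follows from that of $\beta_c$.

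Let $g$ be loxodromic. Keep the notation of Lemma \ref{lem:lox}, and fix $x\in X_b$. For $n\ge1$, put
\[a^\pm(n)=d^\pm(X_b,g^nX_b).\]
We claim that, for each sign, $a^\pm(n)$ is realized by a geodesic that starts at bounded distance from $x$, and also by one that ends at bounded distance from $g^nx$. In case (ii), one geodesic does both.

In case (i), the element $z=z_{Q^-}$ fixes every $g^jb$. So it preserves $X_b$, $g^nX_b$, $Q^+$ and $g^nQ^-$. By (G3), applied to a minimizing geodesic and, with the other sign, to its reverse, the geodesic ends near $g^nQ^-$ and starts near $Q^+$. Translating it by powers of $z$ proves the claim.

In case (ii), we may assume that $n\ge2$. Let $u_j$ be the first point of a minimizing geodesic in $g^jX_b$, and let $S_j=d(u_0,u_j)$. After a translation, $[u_j,u_{j+2}]$ and $[g^jx,g^{j+2}x]$ are crossings. Hence
\begin{equation}\label{eq:uj}
d(u_j,g^jx)\preceq S_{j+2}-S_j\qquad(0\le j\le n-2).
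\end{equation}
By minimality, $d^\pm(u_0,u_j)\le d^\pm(x,u_j)$. So, for some $C$,
\[S_j\le3d(x,u_j)\le C(j+1)+C(S_{j+2}-S_j).\]
With $\theta=C/(C+1)<1$, this gives $S_j\le\theta S_{j+2}+j+1$. Since $S_n\le3n\,d(x,gx)$, iteration yields
\[ S_2\le\sum_{k\ge0}(2k+3)\theta^k+3n\,\theta^{\lfloor n/2\rfloor-1}d(x,gx), \]
which is bounded. By \eqref{eq:uj}, so is $d(u_0,x)$. The same argument applies to the reversed geodesic, and the claim is proved.

A path from $X_b$ to $g^{n+k}X_b$ meets $g^nX_b$, so $a^\pm(n+k)\ge a^\pm(n)+a^\pm(k)$. The claim allows us to concatenate minimizing paths at bounded cost, so the opposite inequality holds up to $O(1)$. Therefore $a^\pm(n)=n\lambda^\pm+O(1)$ for some numbers $\lambda^\pm$. The claim also gives, for $n\ge1$,
\begin{align*}
h_b^\pm(g^{-n}x)&=d^\pm(x,g^nX_b)=n\lambda^\pm+O(1),\\
h_b^\pm(g^nx)&=d^\mp(X_b,g^nx)=n\lambda^\mp+O(1).
\end{align*}
Let $\|g\|_T$ be the translation length of $g$ in $T$, and put
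\[\Lambda=\lambda^++\lambda^-+\|g\|_T,\qquad\kappa=\tau(g)-\frac{\lambda^+-\lambda^-}{2\varepsilon}.\]
Then, for all $n\in\Z$,
\begin{equation}\label{eq:affine}
D_b(g^nx)=\Lambda|n|+O(1),\qquad t_b(g^nx)=\tau(x)+\kappa n+O(1).
\end{equation}
In case (ii), $a^\pm(n)=d(x,g^nx)\pm\varepsilon n\tau(g)+O(1)$, and so $\kappa=0$.

Let $\mu=\sum_n\mu_n\delta_{g^nx}$. After translating by a power of $g$, we may assume that $\sum_n n\mu_n\in[0,1)$. We must bound $d(\beta\mu,x)$. For the two neighbors $v$ of $b$ on the axis, \eqref{eq:affine} gives $A_{bv}(g^nx)=\pm\Lambda n+O(1)$, with a sign that depends only on $v$. For the other neighbors, $A_{bv}(\mu)\le0$. So $m_b(\mu)$ is bounded, and it suffices to bound $d(p_b(\mu),x)$.

For $n\ne0$, the point $r_b(g^nx)$ lies on $Q^-$ or $Q^+$, at the time given by \eqref{eq:affine}. In case (ii), all these points are at bounded distance from $x$, and we are done. In case (i), both gates are at finite Hausdorff distance from $\gp zx$. So $r_b(g^nx)$ is at bounded distance from $z^{\lfloor\kappa n/N\rfloor}x$. These exponents have bounded mean, and $\beta_b$ is straight on $\gp z$. This proves (T1).

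\subsubsection{Divergence of lines}

Let $\ell,\ell'$ be lines of size at most $R$, with directors $g,g'$, and assume \eqref{eq:close}. Constants now depend on $R$. We have
\[ d_T(\pi\ell(s),\pi\ell(t))=|s-t|\,\|g\|_T/\tau(g)+O(1), \]
and likewise for $\ell'$. The speed $\|g\|_T/\tau(g)$ takes finitely many values, and $\pi$ is $1$-Lipschitz. So the two speeds are equal if $\delta$ is small.

Suppose that they are positive. The elements $h=g^{\tau(g')}$ and $h'=g'^{\tau(g)}$ have the same time and the same bounded translation length. By \eqref{eq:close}, their axes overlap with the same orientation, along a segment that is as long as we wish when $\delta$ is small. Then $h^{-1}h'$ fixes two black vertices, and so preserves a gate. Its time is zero, so it is trivial by (G1).

Suppose now that $g$ and $g'$ are elliptic. After bounded moves and bounded powers, $\ell\subset X_v$ and $\ell'\subset X_{v'}$ for white vertices $v,v'$. If $v=v'$, apply (T2) in $\Gamma_v$. Otherwise, let $b_1,\dots,b_k$ be the black vertices of $[v,v']$, and let $\ell^*\subset X_{b_1}$ be given by (G4). Consider the sequence of lines
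\[ \ell,\ \ell^*,\ Q_{b_2}(v),\ \dots,\ Q_{b_k}(v),\ \ell'. \]
Up to bounded powers of the directors, any two consecutive terms are lines of bounded size in one of the models $Y_{v''}$. A geodesic from $\ell(s)$ to $\ell'(s)$ meets every $X_{b_i}$. By \eqref{eq:gate} and (G4), every term is thus at distance $\preceq L$ from $\ell(s)$, and similarly from $\ell(t)$. So the gap between consecutive terms is $\preceq L$ at times $s$ and $t$, with constants independent of $k$. For small $\delta$, property (T2) in the white groups makes consecutive terms $N'$-parallel, for one integer $N'$ that depends only on $R$. Transitivity proves (T2).

\subsubsection{Conjugators}

Let $g\in\Gamma$, let $x,y\in X$, and put $n=d(x,gx)+d(y,gy)$. Let $\rho(x,y)=\min_{\gamma\in Z(g)}d(\gamma x,y)$. This is a pseudo-metric, unchanged when either argument is translated by $Z(g)$. We must prove that $\rho(x,y)\preceq n$, with constants independent of $g$.

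Suppose that $g$ is loxodromic, and choose $b$ on its axis. The segment $[\pi x,g^3\pi x]$ contains three periods of the axis. So, after translating $x$ by a power of $g$, a geodesic $[x,g^3x]$ is a crossing of length at most $3n$. Do the same for $y$. In case (ii) of Lemma \ref{lem:lox}, $d(x,y)\preceq n$. In case (i), both points are at distance $\preceq n$ from $Q^-$. This set has bounded $\rho$-diameter, since $z_{Q^-}\in Z(g)$.

Suppose that $g$ is elliptic, with fixed subtree $T^g$. We first check that $Z(g)\backslash T^g$ has bounded diameter. This is clear if $T^g$ has at most one black vertex. Otherwise, $g$ preserves a gate $Q\subset X_b$ for each black $b\in T^g$. If $g$ preserves both $(b,Q)$ and $\gamma(b,Q)$, then $g$ and $\gamma^{-1}g\gamma$ stabilize $(b,Q)$ and have the same time. By (G1) they are equal, so $\gamma\in Z(g)$. The number of $Z(g)$-orbits of black vertices in $T^g$ is therefore at most the number of $\Gamma$-orbits of gates. This bounds the diameter.

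A geodesic $[x,gx]$ meets $\pi^{-1}(T^g)$, and its points are moved at most $n$ by $g$. The same holds for $y$. So we may assume that $\pi x$ and $\pi y$ lie in $T^g$ and, after translating by $Z(g)$, that they are at bounded distance.

For each edge $[b,v]$ of $[\pi x,\pi y]$, mark the points $r_b(x)\in X_b$ and $r_vr_b(x)\in X_v$. They are at bounded distance from each other. The Lipschitz maps $r_b$ and $r_v$ commute with $g$, so $g$ moves these points by $\preceq n$. Also mark $x$ and $y$. By (T3) in $\Gamma_c$ and undistortion, two marked points in the same $X_c$ are at $\rho$-distance $\preceq n$. We have joined $x$ to $y$ in a bounded number of such steps. This proves (T3), and Theorem \ref{thm:comb}. \qed

\section{Semi-direct products}

\subsection{Setting and statement}

Let $G$ be torsion-free hyperbolic, let $\Gamma=G\rtimes_\alpha\Z$, and let $\tau$ be the projection to $\Z$. Theorem \ref{thm:poly} is contained in the following statement.

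\begin{theorem}\label{thm:tame}
If $\alpha$ is polynomially growing, then $\Gamma$ is tame.
\end{theorem}

Write $G$ as a free product of $k$ one-ended groups and a free group of rank $r$. We use induction on the Kurosh rank $k+r$. If $G$ is trivial or cyclic, Lemma \ref{lem:central} applies.

Two observations will be used. First, if $\Gamma$ acts on a tree on which $G$ has finitely many orbits of cells, then $\tau$ is non-zero on every cell stabilizer. In particular $\Gamma_c=G_c\rtimes\Z$ for each vertex $c$. Second, in a quasiconvex subgroup of $G$, lengths of conjugacy classes are comparable with their lengths in $G$, since both are comparable with stable length. So polynomial growth can be measured in either group.

\subsection{The one-ended case}

The canonical JSJ tree of $G$ over cyclic groups is invariant under automorphisms \cite{Bow,GL}, so $\Gamma$ acts on it. It is bipartite and cofinite. In $G$, the edge groups and the black vertex groups are infinite cyclic, so black vertices have finite valence. The white vertex groups are quasiconvex and non-elementary, and distinct edge groups at a white vertex intersect trivially. A white vertex is either rigid or of surface type. At a rigid vertex $v$, the image of $\Gamma_v$ in $\operatorname{Out}(G_v)$ is finite; see \cite{Lev} or \cite[\S2.4.2]{DK}.

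We refine this tree as in \cite[\S2.4.2]{DK}, but without taking a power of $\alpha$. At a surface vertex $v$, a generator of $\Gamma_v/G_v$ defines a mapping class. Choose an invariant system of disjoint simple closed geodesics such that the first return map on each complementary piece is periodic or pseudo-Anosov. Polynomial growth excludes the second possibility. Replace $v$, equivariantly, by the tree with a black vertex for each lift of these geodesics to the universal cover, and a white vertex for each complementary region.

The resulting $\Gamma$-tree $T$ still has the properties of edge and vertex groups listed above. Moreover, every $\Gamma_c$ now has finite image in $\operatorname{Out}(G_c)$. A black group $\Gamma_b=\Z\rtimes\Z$ is virtually $\Z^2$, and the square of a stable letter is a central element $z_b$ of positive time.

For white $v$, the centralizer of $G_v$ in $\Gamma_v$ contains an element $z_v$ of positive time. This centralizer is normal, and $\tau$ is injective on it because $G_v$ has trivial center. So $z_v$ is central. The quotient $\Gamma_v/\gp{z_v}$ contains $G_v$ with finite index, and is hyperbolic. Since $z_v$ centralizes the edge groups of $G$ at $v$, which are distinct, it fixes each of these edges. Finally, the common stabilizer of two such edges meets $G$ trivially. It is therefore cyclic, and contains $\gp{z_v}$ with finite index.

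By Lemma \ref{lem:central}, all vertex groups of $T$ are tame. If $T$ is a point, we are done. Otherwise $T$ is transverse of type (II), and Theorem \ref{thm:comb} applies.

\subsection{The freely decomposable case}

Assume that the Kurosh rank is at least $2$. Some power $\alpha^q$ is fully irreducible relative to a proper free factor system \cite[\S2.4.1]{DK}. No element grows exponentially, so by \cite[Lemma 4.2]{DK} this system comes from a free splitting with one edge, $G=H_1*H_2$ or $G=H*\Z$. The suspension of $\alpha^q$ then splits non-trivially over an infinite cyclic group \cite[\S4.3]{DK}.

We need a splitting of $\Gamma$ itself. Papasoglu \cite{Pap} proved that, among finitely presented one-ended groups not commensurable with surface groups, splitting over a two-ended subgroup is invariant under quasi-isometry. This applies here, since $G$ is a finitely generated normal subgroup of infinite index that contains a free group of rank $2$. As $\Gamma$ is torsion-free, it therefore acts minimally on a tree $T$, not a point, without inversions and with infinite cyclic edge stabilizers.

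The normal subgroup $G$ has no fixed point, for it would then fix all of $T$ and be cyclic. Its minimal subtree is $\Gamma$-invariant, hence equal to $T$. Since $G$ is finitely generated, $G\backslash T$ is finite. So $\tau$ is non-zero, and thus injective, on the edge stabilizers.

It follows that $G$ acts with trivial edge stabilizers. Each $G_v$ is a proper free factor, of smaller Kurosh rank, and $\Gamma_v$ is the suspension of a polynomially growing automorphism of $G_v$. By induction, $\Gamma_v$ is tame. Insert a black vertex in the middle of each edge, and color the old vertices white. We obtain a transverse tree of type (I), and Theorem \ref{thm:comb} completes the proof of Theorem \ref{thm:tame}. \qed

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorems 1.1 and 1.2]{DK}, $\Gamma$ is hyperbolic relative to finitely many groups $P_i=A_i\rtimes\Z$, where $A_i$ is quasiconvex in $G$ and the monodromy is polynomially growing. Each $P_i$ is tame by Theorem \ref{thm:tame}. So it has at most linear conjugator length, and a barycenter $\beta$. The formula
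\[\sigma(x,y,u)=\beta\big((1-u)\delta_x+u\delta_y\big)\qquad(0<u<1)\]
defines a Lipschitz bicombing of $P_i$. Proposition \ref{prop:rh} gives both assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dehn}]
Given a loop $x_0,\dots,x_n=x_0$ in a Cayley graph, the points $\sigma(x_0,x_i,j/n)$, for $0\le i,j\le n$, form a grid in which neighbors are at bounded distance. This fills the loop with $O(n^2)$ loops of bounded length, so the Dehn function is at most quadratic. By Gromov's gap theorem, it is at least quadratic unless $\Gamma$ is hyperbolic; see \cite[III.H.2]{BH}. In an asymptotic cone, the limit of $\sigma$ is continuous, and contracts the cone to any chosen point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
The word problem in $\Gamma$ is solvable, so the bound on conjugators solves the conjugacy problem. Let $t$ be the stable letter, with $t^{-1}kt=\alpha(k)$ for $k\in G$. Then $h=\alpha(k)^{-1}gk$ if and only if $th=k^{-1}(tg)k$. Any element of $\Gamma$ that conjugates $tg$ to $th$ can be multiplied by a power of $tg$ so as to lie in $G$. Twisted conjugacy in $G$ thus reduces to conjugacy in $\Gamma$.

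Finally, $\alpha^n(g)$ is conjugate to $h$ in $G$ exactly when an element of $\Gamma$ of time $n$ conjugates $g$ to $h$. Since $\tau$ is Lipschitz, the bound on $|n|$ follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
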